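\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage{enumerate}
\usepackage[sort&compress,comma,authoryear]{natbib}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tH}{\widetilde H}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Sing}{\mathrm{Sing}\,}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\red}{\mathrm{red}}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
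\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Smooth curves without reduced rational degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A traditional way to study a smooth projective curve is to move it, inside its Hilbert scheme, to a reduced curve whose components are rational. For an arithmetically Cohen--Macaulay curve, the trivial lifting of a general hyperplane section is such a limit. Hartshorne's solution of Zeuthen's problem shows that the limit cannot always be a nodal union of lines.

We prove that in general there is no such limit at all, whatever singularities and degrees are allowed for the components. For every $n\geq 3$ and every $\gamma$, we construct irreducible components of the Hilbert scheme of $\PP^n$, with smooth connected general member, in which every reduced curve has a component of geometric genus at least $\gamma$. A generically reduced limit of degree $d$ with only rational components must carry embedded points of total length of order $d^2$. The main tool is an inequality that holds for all degenerations of curves lying on a fixed surface.
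\end{abstract}

\maketitle

\section*{Introduction}

Let $\PP^n$ be the complex projective space and $\Hilb^n_{d,g}$ the Hilbert scheme of its one-dimensional subschemes of degree $d$ and arithmetic genus $g$. Many questions about a smooth curve $C\subset\PP^n$ become combinatorial once $C$ has been specialized to a reduced union of rational curves. It is therefore a basic question whether every irreducible component of $\Hilb^n_{d,g}$ that contains smooth curves also contains such a union.

Liftings are the oldest source of these limits. Lifted monomial ideals define reduced unions of linear spaces. They appear in \citep{Macaulay}, they are the intermediate steps in the proof of the connectedness of the Hilbert scheme in \citep{H66}, and in \citep{MiNa} they are used to produce \emph{stick figures}, that is, nodal unions of lines. The liftings of a fixed hyperplane section are organized into a subscheme of the Hilbert scheme in \citep{BCF}. The simplest of them is the cone, and every smooth arithmetically Cohen--Macaulay curve specializes to the cone over its general hyperplane section.

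Zeuthen's problem, a prize question of 1901, asked whether every family of smooth space curves contains a stick figure. In \citep{H97} Hartshorne gave a negative answer by means of curves on cubic surfaces (see \citep{KuKu} for consequences about surfaces). Those curves still specialize to reduced unions of rational curves (Example \ref{ex:cubic}). If reducedness is dropped, there is no obstruction: by \citep{HLS}, every smooth connected space curve has a locally Cohen--Macaulay specialization supported on a line.

In this paper we show that the question has a negative answer in every $\PP^n$ with $n\geq 3$. In fact, no bound on the genus of the components can be achieved, because a fixed curve of large genus can survive in all reduced limits. We say that an integral curve \emph{dominates} a smooth curve $F$ if its normalization has a non-constant morphism to $F$. Our main result, which is proved in Section \ref{sec:Fermat}, is the following.

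\vskip 1mm
\noindent{\bf Theorem A.} {\em Let $F$ be the Fermat curve of degree $m\geq 7$, let $\gamma=\binom{m-1}{2}$ be its genus and let $3\leq n<\gamma^2$. There are $\varepsilon>0$ and, for infinitely many $d$, an irreducible component $V$ of some $\Hilb^n_{d,g}$ whose general point is a smooth, connected, non-degenerate curve, with the following properties.
\begin{itemize}
\item[(i)] If $W\in V$ is reduced, then the components of $W$ that dominate $F$ have total degree at least $\varepsilon d$, and the sum of their geometric genera is at least $\varepsilon d$. In particular, $W$ has a component of geometric genus at least $\gamma$.
\item[(ii)] If $W\in V$ is generically reduced and none of its components dominates $F$, then the nilradical of $\OO_W$ has length at least $\varepsilon d^2$.
\end{itemize}
}

Both orders of growth are attained in our examples (Remark \ref{rem:sharp}). The degrees $d$ are large, and we do not make them explicit.

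The general curve of $V$ maps onto $F$. For nodal limits this would already suffice, but worse singularities can absorb all the genus. For instance, a complete intersection can map onto $F$ and yet specialize to a reduced union of concurrent lines (Example \ref{ex:cone}). The main difficulty is to exclude this behavior without any information on the singularities of the limit.

We do this for curves $C$ lying on a fixed smooth surface $\Sigma$, which is mapped to $\PP^n$ by a varying linear system of numerical class $H$. To the class $L$ of $C$ we attach a \emph{defect} $\delta_H(L)\geq 0$, which measures how far $L$ is from being a combination of the components of a hyperplane section (Definition \ref{def:defect}). In Theorem \ref{th:inequality} we prove that every generically reduced limit $W$ satisfies
\[
\delta_H(L)\ \leq\ 2\lambda(W)+e(W)^2+c\,d .
\]
Here $\lambda(W)$ is the length of the nilradical, $e(W)$ is the degree of the part of $W$ that comes from curves on $\Sigma$, and $c$ depends only on $\Sigma$ and $H$.

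The paper is organized as follows. After some preliminaries, in Section \ref{sec:carried} we define the terms of the inequality. In Section \ref{sec:genus} we bound from below the genus of a reduced curve lying on a union of surfaces of bounded degree. In Section \ref{sec:degenerations} we show that self-intersection numbers cannot drop when a surface breaks into pieces. These two facts are combined in Section \ref{sec:inequality}. In Sections \ref{sec:backgroundII} and \ref{sec:deforms} we show that, when the class $L$ is rigid, the curves on the images of $\Sigma$ fill components of the Hilbert scheme. In $\PP^3$ the image of $\Sigma$ is not normal, and the point is that the curve forces the double curve of the surface to persist. In Section \ref{sec:Fermat} we check all the hypotheses for $\Sigma=F\times F$.

Three ideas come from earlier work. The principle that a divisor which is far from being Cartier on a degenerating surface acquires embedded points is due to \citep{H97}, where it is worked out for quadrics and cubics. Proposition \ref{prop:semicontinuity} is a version for reducible fibers of the semicontinuity of self-intersections and volumes studied in \cite[Chapter 5]{Kollar}. Curves of large degree on a surface were used to transfer the deformations of the surface to a Hilbert scheme, in projective spaces of large dimension, in \citep{FP} and \citep{Vakil}.

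\section{Setting}

We work over $\CC$, and points are closed unless they are called generic. We identify a point of $\Hilb^n_{d,g}$ with the subscheme that it parameterizes. If $W$ is a one-dimensional projective scheme, $[W]$ denotes its fundamental $1$-cycle. If $W$ is connected and generically reduced, then $[W]=[W_\red]$ and the nilradical of $\OO_W$ has finite length
\[
\lambda(W)=\chi(\OO_W)-\chi(\OO_{W_\red}).
\]

By $(\Delta,0)$ we always denote a smooth connected quasi-projective curve with a marked point, and by $t$ a local parameter at $0$. We replace $\Delta$ by a smaller neighborhood of $0$ whenever this is convenient. For a smooth projective surface $\Sigma$, we denote by $N^1(\Sigma)$ the $\QQ$-vector space of $\QQ$-divisors modulo numerical equivalence $\equiv$.

\begin{remark}\label{rem:basic}\
\begin{enumerate}
\item\label{item:chi} If $Z'\to Z$ is a finite morphism of reduced projective curves which is an isomorphism between dense open subsets, then $\chi(\OO_Z)\leq\chi(\OO_{Z'})$. A reduced curve $Z\subset\PP^n$ satisfies $\chi(\OO_Z)\leq h^0(\OO_Z)\leq\deg Z$.
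\item\label{item:negativity} We will use the \emph{negativity lemma} \cite[Lemma 3.39]{KM}. Let $f$ be a proper birational morphism of normal varieties and $D$ a $\QQ$-Cartier divisor on its source. If $D$ has degree $\leq 0$ on all the curves contracted by $f$ and $f_*D$ is effective, then $D$ is effective.
\end{enumerate}
\end{remark}

\section{Background I: divisors on normal surfaces}\label{sec:backgroundI}

We refer to \citep{Mumford,Sakai}. Let $X$ be a normal projective surface and $\rho\colon\widetilde X\to X$ a resolution. For a $\QQ$-divisor $D$ on $X$, the pull-back $\rho^*D$ is the unique $\QQ$-divisor that pushes forward to $D$ and has degree zero on all exceptional curves. One sets $D\cdot D':=\rho^*D\cdot\rho^*D'$, and $D$ is \emph{nef} if $D\cdot\Gamma\geq0$ for every curve $\Gamma\subset X$. We need the following standard properties.

\begin{enumerate}[(a)]
\item The pull-back of an effective divisor is effective. Hence distinct integral curves have non-negative intersection, and $\Gamma^2\geq\widetilde\Gamma^2$ for an integral curve $\Gamma$ with strict transform $\widetilde\Gamma$.
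\item (Hodge index theorem.) If $N^2>0$, then $D^2N^2\leq(D\cdot N)^2$ for every $D$.
\item If $h\colon Y\to X$ is a finite surjective morphism of normal surfaces, then $D\cdot h^*N=h_*D\cdot N$ and $(h^*N)^2=(\deg h)N^2$.
\item For a Weil divisor $D$ we have $\rho_*\OO_{\widetilde X}(\lfloor\rho^*D\rfloor)=\OO_X(D)$. In particular, if $D$ is nef, asymptotic Riemann--Roch on $\widetilde X$ gives $h^0(X,\OO_X(lD))=\frac12 l^2D^2+O(l)$ for sufficiently divisible $l$.
\end{enumerate}

If $H$ is ample and $D$ is any Weil divisor, then $D+kH$ is nef for $k\gg0$. Indeed, some $D+k_0H$ is linearly equivalent to an effective divisor, and by (a) only the finitely many components of this divisor have to be tested.

\section{Curves carried by a surface}\label{sec:carried}

Let $\Sigma$ be a smooth connected projective surface and $H\in N^1(\Sigma)$ the class of an effective ample divisor. We set $s:=H^2$.

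\begin{definition}\label{def:carried}
Let $L$ be the class of a smooth connected curve on $\Sigma$, let $d:=L\cdot H$ and $2g-2:=L^2+K_\Sigma\cdot L$. We denote by $\cZ^n(\Sigma,H,L)\subset\Hilb^n_{d,g}$ the set of the curves $\varphi(C)$, where
\begin{itemize}
\item[(i)] $\varphi\colon\Sigma\to\PP^n$ is a morphism with $\varphi^*\OO(1)\equiv H$;
\item[(ii)] $C\subset\Sigma$ is a smooth connected curve such that $C\equiv L$ and $\varphi|_C$ is a closed embedding.
\end{itemize}
\end{definition}

The pairs $(\varphi,C)$ are parameterized by a scheme of finite type, which maps to $\Hilb^n_{d,g}$ with image $\cZ^n(\Sigma,H,L)$. Every scheme in the closure of this set is connected, being a flat limit of connected curves.

For an effective divisor $D\equiv H$, let $U_D\subseteq N^1(\Sigma)$ be the span of the irreducible components of $D$. There are only finitely many subspaces $U_D$, because the curves on $\Sigma$ of degree at most $s$ form a bounded family. Since $H\in U_D$, the orthogonal complement $U_D^\perp$ is negative definite and $N^1(\Sigma)=U_D\oplus U_D^\perp$.

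\begin{definition}\label{def:defect}
For $L\in N^1(\Sigma)$, let $L_D$ be the component of $L$ in $U_D^\perp$. The \emph{defect} of $L$ is
\[
\delta_H(L):=\min\{-L_D^2\ :\ D\text{ effective},\ D\equiv H\}.
\]
\end{definition}

We have $\delta_H(kL)=k^2\delta_H(L)$, and $\delta_H(L)>0$ if and only if $L$ belongs to none of the subspaces $U_D$.

\begin{definition}\label{def:inherited}
An integral curve $Z\subset\PP^n$ is \emph{inherited from $\Sigma$} if it is birational to an integral curve $\Gamma\subset\Sigma$ with $\deg Z\leq H\cdot\Gamma$. For a one-dimensional scheme $W\subset\PP^n$, we denote by $e(W)$ the total degree of the components of $W_\red$ that are inherited from $\Sigma$.
\end{definition}

The next two examples show why neither curves on cubic surfaces nor hypersurface sections can be used to prove Theorem A.

\begin{example}\label{ex:cubic}
Let $C$ be a smooth connected curve, other than a line, on a smooth cubic surface. For a suitable presentation of the surface as a blow-up of the plane, the class of $C$ is $a\ell-\sum b_ie_i$ with $b_1\geq\dots\geq b_6\geq0$ and $a\geq b_1+b_2+b_3$. It is then a non-negative integral combination of $\ell$, $\ell-e_1$, $2\ell-e_1-e_2$ and $3\ell-e_1-\dots-e_j$ for $3\leq j\leq6$. Each of these classes contains infinitely many integral rational curves, given by lines, conics and nodal cubics in the plane. So $|C|$ contains a reduced union of rational curves.
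\end{example}

\begin{example}\label{ex:cone}
Let $C\subset\PP^n$ be a smooth curve of degree $d$ that meets the hyperplane $x_n=0$ transversally in $Y$. Substituting $tx_n$ for $x_n$ in the ideal of $C$ and letting $t$ go to $0$, we obtain a generically reduced limit $W$. The curve $W_\red$ is the trivial lifting of $Y$, which consists of $d$ concurrent lines. If $C$ is arithmetically Cohen--Macaulay, then $W=W_\red$. This applies to the intersection of the cone over a smooth plane curve $F$ with a general surface of $\PP^3$, which is a smooth curve dominating $F$.
\end{example}

\section{The genus of reduced curves on surfaces of bounded degree}\label{sec:genus}

In this section we prove an adjunction inequality whose error term does not depend on the singularities of the surfaces.

\begin{lemma}\label{lemma:one surface}
For every $s$ there is a constant $c_0(s)\geq0$ with the following property. Let $T\subset\PP^3$ be an integral surface of degree at most $s$, $X$ its normalization and $H_X$ the pull-back of a plane. Let $\Gamma\subset X$ be a reduced curve, possibly empty, with no component over $\Sing T$. Then $N:=\Gamma+sH_X$ is nef and
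\[
0<N^2\leq-2\chi(\OO_\Gamma)+(2s+3)\,\Gamma\cdot H_X+c_0(s).
\]
\end{lemma}

\begin{proof}
Let $\rho\colon\widetilde X\to X$ be the minimal resolution and $K$ its canonical divisor. We keep the name $H_X$ for $\rho^*H_X$. Let $q$ be the number of exceptional curves and $p$ the length of $R^1\rho_*\OO_{\widetilde X}$, so that $\chi(\OO_X)=\chi(\OO_{\widetilde X})+p$.

The integers $p$ and $q$ are bounded in terms of $s$. Indeed, in any integral family of surfaces $T$, after a generically finite base change, the normalization and a resolution of the generic member spread out to a fiberwise normalization and resolution over a dense open set. We may assume that the Euler characteristics and the number of exceptional curves are constant there, and we conclude by Noetherian induction.

By adjunction, $K\sim(\deg T-4)H_X-\Theta$, where $\Theta$ is supported over $\Sing T$ and $\rho_*\Theta$ is the conductor divisor. As $K$ has non-negative degree on the exceptional curves, $\Theta$ is effective by the negativity lemma. So a component $\Gamma_1$ of $\Gamma$, with strict transform $\widetilde\Gamma_1$, satisfies
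\[
\Gamma\cdot\Gamma_1\geq\widetilde\Gamma_1^2\geq-2-K\cdot\widetilde\Gamma_1\geq-2-(s-4)H_X\cdot\Gamma_1\geq-sH_X\cdot\Gamma_1 .
\]
Hence $N$ is nef, and $N^2\geq sN\cdot H_X>0$.

The divisor $K+3H_X$ is nef. Indeed, by the cone theorem \cite[Theorem 1.24]{KM}, every $K$-negative extremal ray contains a curve of $K$-degree at least $-3$. This curve is not $\rho$-exceptional, so its $H_X$-degree is at least $1$. It follows that $K\cdot\rho^*\Gamma\geq-3\,\Gamma\cdot H_X$.

Write $\Gamma':=\lceil\rho^*\Gamma\rceil=\rho^*\Gamma+\Xi$, where $\Xi=\sum\xi_aA_a$, the $A_a$ are the exceptional curves and $0\leq\xi_a<1$. Since $A_a^2<0$, we have
\[
\Xi\cdot(\Xi+K)\geq\sum_a\xi_a(\xi_aA_a^2+K\cdot A_a)\geq\sum_a\xi_a(A_a^2+K\cdot A_a)\geq-2q .
\]
By property (d) of Section \ref{sec:backgroundI}, $\rho_*\OO_{\widetilde X}(-\Gamma')=\OO_X(-\Gamma)$. The Leray spectral sequence then gives $\chi(\OO_X(-\Gamma))\geq\chi(\OO_{\widetilde X}(-\Gamma'))$. By Riemann--Roch,
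\[
2\chi(\OO_\Gamma)\leq2p-\Gamma'\cdot(\Gamma'+K)\leq2p-\Gamma^2+3\,\Gamma\cdot H_X+2q .
\]
Since $N^2\leq\Gamma^2+2s\,\Gamma\cdot H_X+s^3$, the statement follows.
\end{proof}

\begin{proposition}\label{prop:genus}
For every $s$ there is a constant $c_1(s)$ with the following property. Let $Z\subset\PP^n$ be a reduced curve of degree $d\geq1$, where $n\geq3$. For $i$ in a finite set $I$, let $g_i\colon Y_i\to\PP^n$ be a finite morphism from a normal projective surface, $H_i:=g_i^*\OO(1)$, and $C_i$ an effective $\QQ$-divisor on $Y_i$. If $\sum_iH_i^2\leq s$ and $\sum_ig_{i*}C_i\leq[Z]$, then
\[
\sum_{i\in I}C_i^2\leq-2\chi(\OO_Z)+c_1(s)\,d .
\]
\end{proposition}

\begin{proof}
We take $c_1(s):=2s+5+s\,c_0(s)$. If $I$ is empty, we apply Remark \ref{rem:basic}\eqref{item:chi}. Otherwise, let $T$ be the reduced surface $\bigcup_i g_i(Y_i)$, which has degree at most $s$. Let $T_j$ be its components and $X_j$ their normalizations.

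A general linear projection maps $T$ finitely and birationally onto a surface $\overline T\subset\PP^3$. Let $T'\subset T$ be the preimage of $\Sing\overline T$. Then $T\setminus T'$ is smooth. Using a general polar of $\overline T$, we find a hypersurface of degree $s$ that contains $T'$ and none of the $T_j$.

Let $\Gamma_j\subset X_j$ be the strict transform of the union of the components of $Z$ that lie in $T_j$ and not in $T'$. Let $Z'$ be the union of the components of $Z$ that are not used for any $j$. By Remark \ref{rem:basic}\eqref{item:chi},
\begin{equation}\label{eq:chi sum}
\chi(\OO_Z)\leq\sum_j\chi(\OO_{\Gamma_j})+\chi(\OO_{Z'})\leq\sum_j\chi(\OO_{\Gamma_j})+d .
\end{equation}
Lemma \ref{lemma:one surface} applies to $\Gamma_j$ and $N_j:=\Gamma_j+sH_{X_j}$.

Fix $j$ and let $I_j$ be the set of the indices $i$ with $g_i(Y_i)=T_j$. For $i\in I_j$, the morphism $g_i$ factors through a finite surjective morphism $h_i\colon Y_i\to X_j$. Since $Z$ is reduced, the effective $\QQ$-divisor $\sum_{i\in I_j}h_{i*}C_i$ has coefficients at most $1$. Each of its components belongs to $\Gamma_j$ or lies over $T'$. So this divisor is bounded above by the sum of $\Gamma_j$ and a member of $|sH_{X_j}|$. As $N_j$ is nef, the numbers $a_i:=h_{i*}C_i\cdot N_j$ are non-negative and $\sum_{i\in I_j}a_i\leq N_j^2$.

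We have $(h_i^*N_j)^2\geq N_j^2>0$, so the Hodge index theorem on $Y_i$ gives $C_i^2\leq a_i^2/N_j^2$. Therefore
\[
\sum_{i\in I_j}C_i^2\leq\frac{\bigl(\sum_{i\in I_j}a_i\bigr)^2}{N_j^2}\leq N_j^2 .
\]
There are at most $s$ indices $j$, and $\sum_j\Gamma_j\cdot H_{X_j}\leq d$. We conclude by summing over $j$ and using Lemma \ref{lemma:one surface} and \eqref{eq:chi sum}.
\end{proof}

\section{Degenerations of divisors}\label{sec:degenerations}

Throughout this section, $\cY$ is a normal integral threefold with a finite morphism to $\PP^n\times\Delta$. We assume that the fibers $\cY_t$ are smooth connected surfaces for $t\neq0$ and that $\cY_0$ is generically reduced. Let $f\colon\cX\to\cY$ be a projective birational morphism from a smooth threefold. We assume that $f$ is an isomorphism over $\Delta\setminus\{0\}$ and that the support of $\cX_0$ has simple normal crossings. We denote by $\psi\colon\cX\to\PP^n$ the induced morphism and by $\tH$ the pull-back of a general hyperplane.

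Let $E_1,\dots,E_r$ be the components of $\cX_0$ that are not contracted by $f$. They have multiplicity one in $\cX_0$. The other components $G_a$ are the $f$-exceptional divisors. If $Y_i$ is the normalization of $f(E_i)$, we have a birational morphism $f_i\colon E_i\to Y_i$ and a finite morphism $g_i\colon Y_i\to\PP^n$. We set $H_i:=g_i^*\OO(1)$.

\begin{definition}\label{def:balanced}
A $\QQ$-divisor $D$ on $\cX$ is \emph{balanced} if
\begin{itemize}
\item[(i)] its support contains none of the $E_i$;
\item[(ii)] there is a finite subset of $\cY$ such that $D$ has degree zero on every curve contracted by $f$ to a point outside this subset.
\end{itemize}
In this case we set $D_{(i)}:=f_{i*}(D|_{E_i})$, and we denote by $D_t$ the restriction of $D$ to a general fiber.
\end{definition}

Condition (ii) holds if and only if, whenever $f(G_a)$ is a curve, $D$ has degree zero on the general fiber of $G_a\to f(G_a)$. Indeed, the components of this fiber are numerically equivalent to each other, by Stein factorization. The divisor $\tH$ is balanced.

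\begin{lemma}\label{lemma:sharp}
Let $\cC\subset\cX$ be a prime divisor that dominates $\Delta$. There is a balanced $\QQ$-divisor $\cC^\sharp=\cC+\sum_ab_aG_a$ with $b_a\geq0$ such that
\[
\sum_{i=1}^rg_{i*}\,\cC^\sharp_{(i)}=\psi_*[\cC_0].
\]
\end{lemma}

\begin{proof}
We set $b_a=0$ when $f(G_a)$ is a point. Let $y$ be the generic point of a curve in $\cY_0$. Then $\cX\times_\cY\Spec\OO_{\cY,y}$ is a resolution of a normal two-dimensional local ring, and its exceptional curves correspond to the $G_a$ that dominate the closure of $y$. On this resolution, any two divisors without common non-exceptional components have an intersection number, computed by lengths over $\OO_{\cY,y}$. The form is negative definite on the exceptional curves \cite[Lemma 14.1]{Lipman}. So there are unique coefficients $b_a$, which are non-negative, such that $(\cC^\sharp\cdot G_a)=0$ for all these $G_a$. Doing this for every $y$, we obtain a balanced divisor.

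On the same resolution, the principal divisor $\cX_0$ has intersection zero with every $G_a$. Hence
\[
(\cC\cdot\cX_0)=(\cC^\sharp\cdot\cX_0)=\sum_i(\cC^\sharp\cdot E_i).
\]
The first term is the multiplicity of $f_*[\cC_0]$ at $y$, and the last one is the multiplicity of $\sum_if_*(\cC^\sharp|_{E_i})$ at $y$. So these two cycles are equal, and we push them forward to $\PP^n$.
\end{proof}

\begin{proposition}\label{prop:semicontinuity}
We have $\sum_iH_i^2=\tH_t^2$, and every balanced $\QQ$-divisor $D$ satisfies
\[
D_t^2\leq\sum_{i=1}^rD_{(i)}^2 .
\]
\end{proposition}

\begin{proof}
The cycle $\tH\cdot G_a$ is either zero or a sum of general fibers of $G_a\to f(G_a)$, so $D\cdot\tH\cdot G_a=0$. Hence
\[
D_t\cdot\tH_t=D\cdot\tH\cdot\cX_0=\sum_iD\cdot\tH\cdot E_i=\sum_iD_{(i)}\cdot H_i .
\]
For $D=\tH$ this is the first assertion. It also follows that $\sum_iD_{(i)}^2-D_t^2$ does not change if we add a multiple of $\tH$ to $D$. So we may assume that $D$ has integral coefficients, that it is ample on the generic fiber and that all the $D_{(i)}$ are nef.

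Let $R:=\OO_{\Delta,0}$ and let $M_l$ be the module of the global sections of $\OO(l\,f_*D)$ on $\cY\times_\Delta\Spec R$. It is finitely generated and torsion-free over $R$, hence free, and its rank is $\frac12l^2D_t^2+O(l)$. A rational function $u\in M_l$ is regular at the generic point of every $E_i$. Since $t$ vanishes to order exactly one along each $E_i$, the function $u$ restricts to zero on all the $E_i$ if and only if $u\in tM_l$.

Let $u\in M_l$ be non-zero. We apply the negativity lemma to $\mathrm{div}(u)+lD$, near $\cX_0$ and over the complement of a finite subset of $\cY$. It shows that all the components of $\cX_0$ that have negative coefficient in this divisor are contracted to points by $f$. If $u|_{E_i}\neq0$, we restrict to $E_i$ and push forward to $Y_i$, and we obtain that $u|_{E_i}$ is a section of $\OO_{Y_i}(lD_{(i)})$. Thus we have an injective map
\[
M_l/tM_l\longrightarrow\bigoplus_{i=1}^rH^0\bigl(Y_i,\OO_{Y_i}(lD_{(i)})\bigr).
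\]
We conclude by comparing dimensions for large and divisible $l$, using property (d) of Section \ref{sec:backgroundI}.
\end{proof}

\section{The defect bounds all generically reduced limits}\label{sec:inequality}

We return to the notation of Section \ref{sec:carried}. When the morphism $\varphi$ degenerates, all the new components of the limit surface lie over a single divisor $D\equiv H$. They do not see the class $L_D$, so we can subtract it from $L$ before we apply Proposition \ref{prop:semicontinuity}. This gains the amount $-L_D^2$.

\begin{theorem}\label{th:inequality}
There is a constant $c$, depending only on $\Sigma$ and $H$, with the following property. For every $n\geq3$ and every $L$, each generically reduced scheme $W$ in the closure of $\cZ^n(\Sigma,H,L)$ satisfies
\[
\delta_H(L)\leq2\lambda(W)+e(W)^2+c\,d,\qquad\text{where }d=L\cdot H .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the model.} There are a pointed curve $(\Delta,0)$ and a family of pairs $(\varphi_t,C_t)$ over $\Delta\setminus\{0\}$, as in Definition \ref{def:carried}, such that $W$ is the flat limit of the curves $\varphi_t(C_t)$. Since $H$ is ample, the morphism
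\[
\Sigma\times(\Delta\setminus\{0\})\to\PP^n\times(\Delta\setminus\{0\})
\]
is finite. Let $\cY$ be the normalization, in the function field of $\Sigma\times\Delta$, of the closure of its image in $\PP^n\times\Delta$. Over $\Delta\setminus\{0\}$ it coincides with the product family. After a base change that extracts a suitable root of $t$, we may assume that $\cY_0$ is generically reduced.

The pull-back of $\OO(1)$ extends to a line bundle $\cH$ on $\Sigma\times\Delta$. We multiply the $n+1$ sections that define $\varphi_t$ by a common power of $t$, so that they are regular and do not all vanish on $\Sigma\times\{0\}$. Their common zero set $B$ is then contained in an effective divisor $D\equiv H$ of $\Sigma=\Sigma\times\{0\}$.

Let $\pi\colon\cX\to\Sigma\times\Delta$ be a log resolution of their base ideal and of $\Sigma\times\{0\}$, which is an isomorphism outside $B$. We obtain morphisms $\psi\colon\cX\to\PP^n$ and $f\colon\cX\to\cY$ as in Section \ref{sec:degenerations}, and
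\[
\tH\sim\pi^*\cH-\Phi,
\]
where $\Phi$ is an effective divisor with support $\pi^{-1}(B)$. The components of $\cX_0$ are the components of $\Phi$ and the strict transform $\Sigma'$ of $\Sigma\times\{0\}$. The surface $\Sigma'$ may or may not be contracted by $f$. We note that
\begin{equation}\label{eq:moving part}
\pi_*(\tH|_{\Sigma'})\equiv H-\pi_*(\Phi|_{\Sigma'}),
\end{equation}
where $\pi_*(\Phi|_{\Sigma'})$ is effective and supported on $D$.

\emph{Step 2: two balanced divisors.} Let $\cC\subset\cX$ be the closure of the family of the curves $C_t$. It maps properly and birationally onto the total space of the flat family with special fiber $W$. Hence $\psi_*[\cC_0]=[W]=[Z]$, where $Z:=W_\red$. We take $\cC^\sharp$ as in Lemma \ref{lemma:sharp}, and from now on we write $C_i:=\cC^\sharp_{(i)}$ for $i=1,\dots,r$. These divisors are effective and
\begin{equation}\label{eq:cycle}
\sum_ig_{i*}C_i=[Z].
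\end{equation}

We represent $L_D\in U_D^\perp$ by a $\QQ$-divisor $M$ on $\Sigma$ whose support does not contain the image of any component of $\cX_0$, and we set $\cM:=\pi^*(M\times\Delta)$. A curve in the support of $\Phi$ is mapped by $\pi$ to a point or onto a component of $D$. So $\cM$ is numerically trivial on every component of $\Phi$. Moreover, the class in \eqref{eq:moving part} belongs to $U_D$, which gives
\begin{equation}\label{eq:orthogonal}
\cM\cdot\tH\cdot\Sigma'=0 .
\end{equation}
If $f(\Sigma')$ is a curve, then $\tH|_{\Sigma'}$ is numerically a positive multiple of a general fiber of $\Sigma'\to f(\Sigma')$. Therefore $\cM$ is balanced in all cases.

We have $(L-M)^2=L^2-M^2\geq L^2+\delta_H(L)$. Proposition \ref{prop:semicontinuity}, applied to $\cC^\sharp-\cM$, gives
\begin{equation}\label{eq:key}
L^2+\delta_H(L)\leq\sum_{i=1}^r\bigl(C_i-\cM_{(i)}\bigr)^2 .
\end{equation}

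\emph{Step 3: the components other than $\Sigma'$.} Let $I$ be the set of the indices $i$ with $E_i\neq\Sigma'$. For $i\in I$ the divisor $\cM_{(i)}$ is numerically trivial. By Proposition \ref{prop:semicontinuity} and \eqref{eq:cycle}, we can apply Proposition \ref{prop:genus}, and we obtain
\begin{equation}\label{eq:others}
\sum_{i\in I}\bigl(C_i-\cM_{(i)}\bigr)^2=\sum_{i\in I}C_i^2\leq-2\chi(\OO_Z)+c_1(s)\,d .
\end{equation}

\emph{Step 4: the component $\Sigma'$.} If $\Sigma'$ is contracted by $f$, there are no other terms in \eqref{eq:key}. Otherwise, say $\Sigma'=E_1$. We claim that $C_1\cdot H_1\leq e(W)+s$.

By \eqref{eq:cycle} the coefficients of $C_1$ are at most $1$. So it suffices to bound the sum of the numbers $\tH\cdot\Gamma$, where $\Gamma$ runs over the curves in the support of $\cC^\sharp|_{\Sigma'}$ that are not contracted by $\psi$. As $\tH$ is nef on $\Sigma'$, the curves that lie in the support of $\Phi$ contribute at most
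\[
\tH\cdot\Phi\cdot\Sigma'=\tH\cdot\pi^*\cH\cdot\Sigma'-\tH^2\cdot\Sigma'\leq H\cdot\pi_*(\tH|_{\Sigma'})\leq s,
\]
where the last inequality follows from \eqref{eq:moving part}.

All the $G_a$ are components of $\Phi$, so each remaining curve $\Gamma$ is a component of $\cC_0$. It is birational to $\pi(\Gamma)\subset\Sigma$, and $\tH\cdot\Gamma\leq H\cdot\pi(\Gamma)$. Since the cycle $\psi_*[\cC_0]$ is reduced, $\psi$ maps these curves birationally onto distinct components of $Z$. Those components are inherited from $\Sigma$, so the remaining curves contribute at most $e(W)$. This proves the claim.

By \eqref{eq:orthogonal} we have $\cM_{(1)}\cdot H_1=0$. Since $H_1^2\geq1$, the Hodge index theorem gives
\begin{equation}\label{eq:main component}
\bigl(C_1-\cM_{(1)}\bigr)^2\leq(C_1\cdot H_1)^2\leq(e(W)+s)^2 .
\end{equation}

\emph{Step 5: conclusion.} By flatness and adjunction,
\[
-2\chi(\OO_Z)=-2\chi(\OO_W)+2\lambda(W)=L^2+K_\Sigma\cdot L+2\lambda(W).
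\]
Together with \eqref{eq:key}, \eqref{eq:others} and \eqref{eq:main component}, this gives
\[
\delta_H(L)\leq2\lambda(W)+(e(W)+s)^2+K_\Sigma\cdot L+c_1(s)\,d .
\]
Choose $c_2$ such that $c_2H-K_\Sigma$ is ample, so that $K_\Sigma\cdot L\leq c_2d$. Since $e(W)\leq d$, we can take $c:=c_1(s)+c_2+2s+s^2$.
\end{proof}

\section{Background II: generic projections and deformations of pairs}\label{sec:backgroundII}

To apply Theorem \ref{th:inequality} to a whole component of a Hilbert scheme, we have to control all the deformations of a curve $\varphi(C)$. We will use three classical results.

\begin{theorem}\label{th:ordinary} {\rm(\citep{Mather}, \cite[Chapter 4, Section 6]{GH})}
Let $H$ be a very ample divisor on a smooth projective surface $\Sigma$, with $h^0(H)\geq4$. Four general sections of $H$ define a finite birational morphism from $\Sigma$ onto a surface $S\subset\PP^3$ with \emph{ordinary singularities}. This means that, at each singular point, $S$ has analytic equation $w^2=u^2$ (double point), $w^2=u^2v$ (pinch point) or $uvw=0$ (triple point).
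\end{theorem}

There are finitely many pinch points and triple points, and $\Sigma\to S$ is an immersion except over the pinch points.

\begin{theorem}\label{th:Halphen} {\rm\citep{GP}}
Let $C\subset\PP^3$ be a smooth connected curve of degree $d>s(s+1)$ and genus $g$ that lies on no surface of degree at most $s$. Then
\[
2g-2\leq\frac{d^2}{s+1}+(s-3)d .
\]
\end{theorem}

\begin{theorem}\label{th:connected} {\rm\cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2}}
Let $A$ be a complete Noetherian local domain of dimension at least $3$ and $t$ an element of its maximal ideal. Then the punctured spectrum of $A/(t)$ is connected.
\end{theorem}

\begin{definition}\label{def:rigid}
A class $\alpha\in N^1(\Sigma)\otimes\CC\subseteq H^1(\Sigma,\Omega^1_\Sigma)$ is \emph{rigid} if the contraction map
\[
H^1(\Sigma,T_\Sigma)\to H^2(\Sigma,\OO_\Sigma),\qquad\xi\mapsto\xi\cdot\alpha,
\]
is injective.
\end{definition}

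The rigid classes form a Zariski open cone. The name is justified by the following well-known fact.

\begin{lemma}\label{lemma:rigid}
Assume that $H^0(\Sigma,T_\Sigma)=0$ and let $\mathcal L$ be a line bundle on $\Sigma$ whose class is rigid. Consider a smooth projective family over $(\Delta,0)$ with special fiber $\Sigma$. If $\mathcal L$ extends to the family, then the family is analytically trivial near $0$.
\end{lemma}

\begin{proof}
By \cite[Theorem 3.3.11]{Sernesi}, the space $\mathcal T$ of the first order deformations of the pair $(\Sigma,\mathcal L)$ fits into an exact sequence
\[
H^1(\OO_\Sigma)\to\mathcal T\to H^1(T_\Sigma)\to H^2(\OO_\Sigma),
\]
where the last map is the contraction with $c_1(\mathcal L)$. So the first map is surjective. In characteristic zero, the deformations of $\mathcal L$ on the fixed surface $\Sigma$ are unobstructed. A morphism of deformation functors that has smooth source and is surjective on tangent spaces is surjective. Hence, in every infinitesimal deformation of the pair, the surface deforms trivially. Since $H^0(T_\Sigma)=0$, the Kuranishi family of $\Sigma$ is universal, and the classifying map of the given family is constant.
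\end{proof}

\section{The surface deforms with the curve}\label{sec:deforms}

In the next two lemmas, $S\subset\PP^3$ is an integral surface of degree $s$ with ordinary singularities, $\Sigma$ is its normalization and $\Lambda:=\Sing S$. We denote by $\cS\subset\PP^3\times\Delta$ a flat family of surfaces with $\cS_0=S$.

\begin{lemma}\label{lemma:persist}
Let $\cC\subset\cS$ be a smooth projective family of curves over $\Delta$. Assume that $\cC_0$ is connected, is not contained in $\Lambda$ and contains no pinch point or triple point. Assume also that $\cC_0$ meets every component of $\Lambda$ in more than $s(s-1)^2$ distinct points. Then every component of $\Lambda$ lies in a two-dimensional component of $\Sing\cS$.
\end{lemma}

\begin{proof}
We choose affine coordinates $u,v,z$ on an affine chart that contains $\cC_0\cap\Lambda$, such that the level planes of $z$ are transversal to $\Lambda$ at these points. Let $P(u,v,z,t)$ be an equation of $\cS$.

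Let $q\in\cC_0\cap\Lambda$. As a function of $u$ and $v$, $P$ has a non-degenerate critical point at $q$. By the Morse lemma with parameters, there are analytic coordinates $x,y,z,t$ near $q$ in which
\[
P=xy-h(z,t).
\]
The locus $\partial_uP=\partial_vP=0$ is given by $x=y=0$. It follows that $\Lambda$ is given by $x=y=t=0$ and that $h(z,0)=0$.

Suppose that $h$ is not identically zero. We write $h=t^Nh_1$, where $h_1(z,0)$ is not identically zero, and we claim that $h_1(q)=0$. Otherwise, in the regular analytic local ring of $\cC$ at $q$, the product $xy$ is a unit times $t^N$. In this ring $t$ is a prime element, and $x$ and $y$ are not units. So both are divisible by $t$. Then $\cC_0\subset\Lambda$ near $q$, against the hypothesis. This proves the claim.

By the claim and the Weierstrass preparation theorem, for every small $t\neq0$ the function $h(\,\cdot\,,t)$ has an isolated zero close to $z(q)$. It gives an isolated solution, close to $q$, of the system
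\[
P(u,v,z,t)=\partial_uP(u,v,z,t)=\partial_vP(u,v,z,t)=0
\]
in the unknowns $u,v,z$. By B\'ezout's theorem, this system has at most $s(s-1)^2$ isolated solutions.

Hence every component of $\Lambda$ contains a point $q$ at which $h$ vanishes identically. Near such a point, $\cS$ is singular along the surface $x=y=0$. The corresponding component of $\Sing\cS$ contains an open piece of the given component of $\Lambda$, and therefore all of it.
\end{proof}

\begin{lemma}\label{lemma:normalization}
Assume that every component of $\Lambda$ lies in a two-dimensional component of $\Sing\cS$. Then, near $0$, the normalization $\cS^\nu$ of $\cS$ is smooth over $\Delta$, with special fiber $\Sigma$.
\end{lemma}

\begin{proof}
There is nothing to prove over the smooth points of $S$. At a double point or a pinch point, the Weierstrass preparation theorem gives an analytic equation $w^2=b(u,v,t)$ for $\cS$, where $b(u,v,0)$ is $u^2$ or $u^2v$. As $\Sing\cS$ has dimension two at this point, $b$ has a repeated factor, say $b=b_1^2b_2$ with $b_1$ not a unit. Up to units, $b_1(u,v,0)$ must be $u$, and $b_2(u,v,0)$ must be $1$ or $v$. So the normalization is given by $(w/b_1)^2=b_2$ and is smooth over $\Delta$.

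The fiber $\cS^\nu_0$ is a generically reduced Cartier divisor in a normal variety, so it is reduced. It is finite and birational over $S$, so its normalization is $\Sigma$. By the previous paragraph, $\Sigma\to\cS_0^\nu$ is an isomorphism, except possibly over the triple points of $S$.

Let $p\in\cS_0^\nu$ lie over a triple point. By Theorem \ref{th:connected}, applied to the completed local ring of $\cS^\nu$ at $p$, the point $p$ has only one preimage $p'\in\Sigma$. Since $\Sigma\to\PP^3$ is an immersion at $p'$, the injective map $\widehat\OO_{\cS^\nu_0,p}\to\widehat\OO_{\Sigma,p'}$ is also surjective. Thus $\cS^\nu_0=\Sigma$, and the flat morphism $\cS^\nu\to\Delta$ is smooth along this fiber.
\end{proof}

\begin{theorem}\label{th:component}
Let $\Sigma$ be a smooth projective surface with $H^0(T_\Sigma)=0$. Let $H$ and $A$ be very ample divisors on $\Sigma$, let $s:=H^2$ and let $3\leq n<h^0(H)$. Assume that the class of $A$ is rigid and that
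\begin{equation}\label{eq:near H}
(s+1)A^2>(A\cdot H)^2 .
\end{equation}
Let $\varphi\colon\Sigma\to\PP^n$ be given by $n+1$ general sections of $H$. For $k\gg0$ and a general $C\in|kA|$, the curve $\varphi(C)$ is non-degenerate and belongs to $\cZ^n(\Sigma,H,kA)$. Moreover, every irreducible component of the Hilbert scheme through $\varphi(C)$ is contained in the closure of $\cZ^n(\Sigma,H,kA)$.
\end{theorem}

\begin{proof}
Assume first that $n=3$. Then $S:=\varphi(\Sigma)$ has ordinary singularities by Theorem \ref{th:ordinary}. A general $C\in|kA|$ is smooth and connected, and it avoids the preimages of the pinch points and of the triple points. The pairs of distinct points of $\Sigma$ with the same image form a family of dimension at most one, and each pair imposes two conditions on $|kA|$. So $C$ contains no such pair, and $\varphi|_C$ is a closed embedding. The curve $C$ is transversal to $\varphi^{-1}(\Lambda)$, so $\varphi(C)$ meets each component of $\Lambda$ in at least $k$ distinct points. We take $k>s(s-1)^2$.

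Let $\cC\subset\PP^3\times\Delta$ be any flat family with $\cC_0=\varphi(C)$. We may assume that its fibers are smooth and connected. It suffices to show that $\cC_t\in\cZ^3(\Sigma,H,kA)$ for all $t$ in an analytic neighborhood of $0$. Indeed, the image of $\Delta$ then lies in the closure of this set, and such curves $\Delta$ cover a dense subset of every component through $\varphi(C)$.

The degree and the genus of $\cC_t$ are given by $d=kA\cdot H$ and $2g-2=k^2A^2+kK_\Sigma\cdot A$. By \eqref{eq:near H} and Theorem \ref{th:Halphen}, for $k\gg0$ every $\cC_t$ lies on a surface of degree $s$. Hence there is a form of degree $s$ with coefficients in $\OO_{\Delta,0}$, not divisible by $t$, that vanishes on $\cC$. It defines a flat family of surfaces $\cS\supset\cC$. Since $d>s^2$, B\'ezout's theorem gives $\cS_0=S$.

By Lemmas \ref{lemma:persist} and \ref{lemma:normalization}, $\cS^\nu$ is a smooth projective family with special fiber $\Sigma$. The strict transform of $\cC$ in $\cS^\nu$ is finite and birational over the smooth surface $\cC$, so it is isomorphic to $\cC$. It is a divisor whose special fiber is $C$. Thus $\OO_\Sigma(C)$ extends to $\cS^\nu$, and $\cS^\nu$ is analytically trivial near $0$ by Lemma \ref{lemma:rigid}. Under a trivialization, the numerical classes of $\OO(1)$ and of $\cC_t$ do not depend on $t$. So $\cC_t\in\cZ^3(\Sigma,H,kA)$ for small $t$.

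Now let $n>3$ and let $\cC\subset\PP^n\times\Delta$ be a flat family with $\cC_0=\varphi(C)$. The first four coordinates embed $\cC_0$ in $\PP^3$, and hence they embed $\cC_t$ for $t$ near $0$. By the case $n=3$, we can identify $\cC_t$ with a curve $C_t\equiv kA$ on $\Sigma$. Under this identification, $\OO_{\cC_t}(1)$ is the restriction of a line bundle $H_t\equiv H$, and the first four coordinates are restrictions of sections of $H_t$ without common zeros. For $k\gg0$ the class $kA-H$ is ample, so $H^1(\Sigma,H_t-C_t)=0$ by Kodaira vanishing. Hence the other coordinates also extend to sections of $H_t$, and $\cC_t\in\cZ^n(\Sigma,H,kA)$.

Finally, $\varphi(C)$ is non-degenerate because $H^0(\Sigma,H-C)=0$.
\end{proof}

\section{The case of a product of Fermat curves}\label{sec:Fermat}

It remains to find a class that is rigid and has positive defect. Let $F$ be the plane curve $x^m+y^m+z^m=0$ with $m\geq7$, and let $\gamma=\binom{m-1}{2}$ be its genus. We take
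\[
\Sigma:=F\times F,\qquad H:=K_\Sigma .
\]
The divisor $H$ is very ample, $h^0(H)=\gamma^2$ and $H^0(T_\Sigma)=0$.

The monomials of degree $m-3$ give a basis $\omega_1,\dots,\omega_\gamma$ of $H^0(K_F)=H^{1,0}(F)$. Let $\eta_1,\dots,\eta_\gamma$ be the dual basis of $H^1(\OO_F)=H^{0,1}(F)$. We regard $H^1(F,\CC)\otimes H^1(F,\CC)$ as a K\"unneth summand of $H^2(\Sigma,\CC)$.

\begin{lemma}\label{lemma:classes}
The classes $\omega_\alpha\otimes\eta_\alpha$ and $\eta_\alpha\otimes\omega_\alpha$ belong to $N^1(\Sigma)\otimes\CC$. For every effective divisor $D\equiv H$, the subspace $U_D$ is different from $N^1(\Sigma)$.
\end{lemma}

\begin{proof}
The group $\mu_m^3$ acts on $F$ by rescaling the coordinates. The form corresponding to $x^iy^jz^l$ is an eigenvector with character $(i+1,j+1,l+1)$. If we take representatives between $1$ and $m-1$, the entries of this character have sum $m$, while those of its inverse have sum $2m$. So the $\omega_\alpha$ and the $\eta_\alpha$ are eigenvectors for $2\gamma$ distinct characters. Hence the projectors onto their spans are linear combinations of automorphisms of $F$. Up to sign, the classes in the statement correspond to these projectors. They are therefore linear combinations of classes of graphs of automorphisms and of fibers of the two projections. In particular, $\dim N^1(\Sigma)\geq2\gamma+2$.

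A divisor $D\equiv H$ has degree $2\gamma-2$ on a fiber of the first projection. Each component of $D$ either is such a fiber or has positive degree on it. So $\dim U_D\leq2\gamma-1$.
\end{proof}

\begin{lemma}\label{lemma:Fermat rigid}
If $a_1,\dots,a_\gamma$ are distinct complex numbers, then the class
\[
\theta:=\sum_\alpha(a_\alpha\,\omega_\alpha\otimes\eta_\alpha+\eta_\alpha\otimes\omega_\alpha)
\]
is rigid.
\end{lemma}

\begin{proof}
We have $H^1(T_\Sigma)=H^1(T_F)\oplus H^1(T_F)$ and $H^1(T_F)=H^0(2K_F)^*$. An element $\xi'$ of the latter space acts by $\xi'\cdot\omega_\alpha=\sum_\beta\xi'(\omega_\alpha\omega_\beta)\eta_\beta$. For $\xi=(\xi',\xi'')$, the coefficient of $\eta_\beta\otimes\eta_\alpha$ in $\xi\cdot\theta$ is therefore
\[
a_\alpha\,\xi'(\omega_\alpha\omega_\beta)\pm\xi''(\omega_\alpha\omega_\beta),
\]
where the sign does not depend on $\alpha$ and $\beta$. Assume that $\xi\cdot\theta=0$. Exchanging $\alpha$ and $\beta$, we see that $\xi'$ and $\xi''$ vanish on all the products $\omega_\alpha\omega_\beta$ with $\alpha\neq\beta$.

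It remains to see that these products span $H^0(2K_F)$, which is spanned by the monomials of degree $2m-6$. Such a monomial is a product of two distinct monomials of degree $m-3$, unless it is a power of a variable. On $F$ we have $x^{2m-6}=-x^{m-6}y^m-x^{m-6}z^m$, and similarly for $y$ and $z$. Since $m\geq7$, the monomials on the right are not powers of a variable.
\end{proof}

\begin{proof}[Proof of Theorem A]
The ample real classes that satisfy \eqref{eq:near H} form an open cone, which contains $H$. The rational points of this cone are Zariski dense in $N^1(\Sigma)\otimes\CC$. By Lemmas \ref{lemma:classes} and \ref{lemma:Fermat rigid}, one of them is rigid and lies outside the finitely many subspaces $U_D$. After taking a multiple, it is the class of a very ample divisor $A$, and
\[
\delta_0:=\frac{\delta_H(A)}{(A\cdot H)^2}>0 .
\]

For $k\gg0$, let $\varphi$ be as in Theorem \ref{th:component}. Let $V$ be an irreducible component of the Hilbert scheme that contains the curves $\varphi(C)$ for general $C\in|kA|$. The general point of $V$ is a smooth, connected, non-degenerate curve of degree $d=kA\cdot H$, and $V$ lies in the closure of $\cZ^n(\Sigma,H,kA)$. We have $\delta_H(kA)=\delta_0d^2$. So, as soon as $d\geq2c/\delta_0$, Theorem \ref{th:inequality} gives
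\begin{equation}\label{eq:final}
2\lambda(W)+e(W)^2\geq\tfrac12\delta_0\,d^2
\end{equation}
for every generically reduced $W\in V$.

Let $\Gamma\subset\Sigma$ be an integral curve, of geometric genus $g'$ and of degrees $d_1,d_2$ over the two factors. One of these degrees is positive, so $\Gamma$ dominates $F$. The Hurwitz formula gives
\[
2g'-2\geq(2\gamma-2)\max\{d_1,d_2\}\geq\tfrac12H\cdot\Gamma .
\]
Hence the components of $W$ that are inherited from $\Sigma$ dominate $F$, and the sum of their geometric genera is at least $e(W)/4$.

If $W$ is reduced, \eqref{eq:final} gives $e(W)\geq d\sqrt{\delta_0/2}$. If no component of $W$ dominates $F$, then $e(W)=0$, and \eqref{eq:final} gives $\lambda(W)\geq\delta_0d^2/4$. So both (i) and (ii) hold with $\varepsilon:=\frac14\min\{\delta_0,\sqrt{\delta_0/2}\}$.
\end{proof}

\begin{remark}\label{rem:sharp}
The orders of growth in Theorem A cannot be improved for these components. The morphism $\varphi$ embeds the union of $k$ general members of $|A|$. This gives a reduced curve in $V$ for which the sum of the geometric genera is linear in $d$. Moreover, $V$ is closed and invariant under projective transformations, so it contains the limit $W$ of Example \ref{ex:cone}. The components of this limit are lines, and $\lambda(W)\leq\binom{d-1}{2}$, because this number bounds the arithmetic genus of a reduced curve of degree $d$. Thus, up to a constant factor, no generically reduced limit with rational components has a shorter nilradical than the one supported on the trivial lifting of a hyperplane section.
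\end{remark}

\begin{remark}
Theorem A concerns irreducible components. We do not know whether a curve of $V$ can be joined to a union of rational curves by a chain of families of reduced curves that passes through other components of the Hilbert scheme.
\end{remark}

\end{document}
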